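# The front of a multidimensional branching random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the front of a branching random walk in $\mathbb R^d$ or $\mathbb Z^d$ up to $o(1)$, without any symmetry assumption. We obtain the law of the process near each point of the front, the limit law of first passage times, the extremal process, the position of the innermost vacant site, and the occupied volume to surface order. The last three are governed by the integral, the infimum and the logarithmic integral of one random function on the sphere. The last two are new even for branching Brownian motion.

## 1. Introduction

Generation $n$ of a supercritical branching random walk (BRW) fills, to first order, a convex body $nK$ [4]. We study the boundary of this cloud in dimension $d\ge2$.

**Known for branching Brownian motion (BBM).** Gärtner [9] located the typical front at radius $\sqrt2t-\frac{d+2}{2\sqrt2}\log t$, and convergence of the Fisher–KPP solution there is proved in [16]. The farthest particle is at distance $\sqrt2t+\frac{d-4}{2\sqrt2}\log t+O_P(1)$ [15], and the error converges in law [12]. Berestycki, Kim, Lubetzky, Mallein and Zeitouni [2] identified the extremal process in terms of the directional derivative martingale of [17]. Kim and Zeitouni [13] described its clusters. Graham, Mytnik and Ryzhik [10] showed that the martingale limit is not in $L^p(S^{d-1})$ for $p\ge\frac{d-1}{d-2}$, and asked whether this is sharp.

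**Known for general BRW.** Following early work of Uchiyama [19], the best results stop at $O(1)$. Bezborodov and Gantert [3] proved tightness of the centred maximal norm under radial symmetry. Blanchet and Zhang [6] proved tightness of centred first passage times and asked for their limit law. For the lattice Fisher–KPP equation, Hu [11] obtains the front along the coordinate axes, up to a bounded phase.

### Setting

Let $\mathbb G$ be $\mathbb R^d$ or $\mathbb Z^d$, with Lebesgue or counting measure $dx$. Consider a BRW $(X_u)$ on $\mathbb G$ started at $0$. Siblings may be dependent. Write $|u|$ for the generation of $u$, $u_j$ for its ancestor in generation $j$, and $(\mathcal F_n)$ for the natural filtration. Put $\Lambda(\lambda)=\log E\sum_{|u|=1}e^{\lambda\cdot X_u}$. We assume:

* **(H1)** Each particle has at least one child, the mean number of children exceeds $1$, and $E(\sum_{|u|=1}e^{t|X_u|})^2<\infty$ for all $t$.
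* **(H2)** The mean offspring measure is not carried by a coset of a proper closed subgroup of $\mathbb G$.
* **(H3)** Each $\theta\in S^{d-1}$ has a positive multiple $\lambda_\theta$ with $\lambda_\theta\cdot\nabla\Lambda(\lambda_\theta)=\Lambda(\lambda_\theta)$.

Hypothesis (H3) is the usual one-dimensional condition, imposed in each direction. Hypothesis (H1) is stronger than what [3, 6] need for tightness. BBM at integer times satisfies all three.

Set $v_\theta=\nabla\Lambda(\lambda_\theta)$, $\Sigma_\theta=\nabla^2\Lambda(\lambda_\theta)$ and $\sigma_\theta^2=\lambda_\theta\cdot\Sigma_\theta\lambda_\theta$. The shape is $K=\{I\le0\}$, where $I$ is the Legendre transform of $\Lambda$, and $v_\theta$ is its boundary point with outer normal $\theta$. Let $\mathfrak m(d\theta)$ be the surface measure of $\partial K$, pulled back by $\theta\mapsto v_\theta$ and divided by $|\lambda_\theta|$. Define
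$$V_\theta(u)=\lambda_\theta\cdot(|u|v_\theta-X_u),\qquad D_n(\theta)=\sum_{|u|=n}V_\theta(u)e^{-V_\theta(u)},\qquad D(\theta)=\liminf_nD_n(\theta),$$
$$h_n(x)=\max_\theta\lambda_\theta\cdot(x-nv_\theta),\qquad y_n(x)=h_n(x)+\tfrac{d+2}2\log n .$$
Let $\theta_n(x)$ be a maximiser. For BBM, $h_n(x)=\sqrt2(|x|-\sqrt2n)$ and $\theta_n(x)=x/|x|$.

Let $\mathcal T$ be the class of a.e. continuous $f:\mathbb G\to[0,1]$ with $f(p)=O(e^{-t|p|})$ for every $t$.

Besides textbook facts, we use three published results.

* **Local limit theorem** [18]. Let $(X_n)$ be the walk whose step law is the mean offspring measure tilted by $e^{\lambda\cdot x-\Lambda(\lambda)}$. Let $Q'$ be a cube, which always means a single site when $\mathbb G=\mathbb Z^d$. Then $n^{d/2}P(X_n\in x+Q')=|Q'|\,\mathsf g((x-n\nabla\Lambda(\lambda))/\sqrt n)+o(1)$, where $\mathsf g$ is the $N(0,\nabla^2\Lambda(\lambda))$ density. This is uniform in $x\in\mathbb G$ and in $\lambda$ in compact sets.
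* **Derivative martingale** [1, 5]. For fixed $\theta$, almost surely $D_n(\theta)\to D(\theta)\in(0,\infty)$ and $W_n(\theta):=\sum_{|u|=n}e^{-V_\theta(u)}\to0$.
* **Madaule's theorem** [14]. If $V_\theta$ is nonlattice, then $\sum_{|u|=n}\delta_{\frac32\log n-V_\theta(u)}$ converges in law to a Cox process of intensity $C_\theta D(\theta)e^{-t}dt$, with $C_\theta>0$, decorated by independent copies of a point process $\mathcal D_\theta$ whose top atom is $0$.

By (H2), $V_\theta$ is nonlattice unless $\mathbb G=\mathbb Z^d$ and $\theta$ is *rational*, that is, proportional to an integer vector.

### Results

**Theorem 1 (the front).** Let $f\in\mathcal T$ with $\int f>0$. There is a continuous function $\theta\mapsto c_\theta(f)>0$ such that, with $k=\lfloor n^{1/4}\rfloor$ and $\theta=\theta_n(x)$,
$$\sup_{x\in\mathbb G}E\,\Big|\,E\Big[\prod_{|u|=n}(1-f(X_u-x))\,\Big|\,\mathcal F_k\Big]-\exp\big(-c_\theta(f)D(\theta)e^{-y_n(x)}\big)\Big|\longrightarrow0 .$$

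**Theorem 2 (first passage).** Suppose $0\in\operatorname{int}K$. Let $B\subset\mathbb G$ be bounded, with positive measure and null boundary. Let $\tau_x$ be the first generation that meets $x+B$, and write $x=Tv_\theta$ with $T>0$. There is a continuous $\hat c_\theta>0$ such that, as $|x|\to\infty$,
$$\sup_n\Big|P(\tau_x>n)-E\exp\big(-\hat c_\theta D(\theta)\,T^{-(d+2)/2}e^{\Lambda(\lambda_\theta)(n-T)}\big)\Big|\longrightarrow0 .$$

Under (H1)–(H3), this answers the question in [6].

Call functions $\phi_n:S^{d-1}\to\mathbb R$ *slow* if $\|\phi_n\|_\infty=O(\log n)$ and $\operatorname{Lip}\phi_n=O(n^{2/3})$. Put $t_n(x)=h_n(x)-\phi_n(\theta_n(x))$.

**Theorem 3 (outermost particles).** Let $\phi_n$ be slow, and suppose $n^{(d-4)/2}e^{-\phi_n}\mathfrak m$ converges weakly to a finite measure $\nu\ne0$. If $\mathbb G=\mathbb Z^d$, assume that $\nu$ does not charge rational directions. Then $\sum_{|u|=n}\delta_{(\theta_n(X_u),\,t_n(X_u))}$ converges in law, for the vague topology, to a Cox process with intensity
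$$\frac{\sigma_\theta\, C_\theta}{(2\pi)^{(d-1)/2}\sqrt{\det\Sigma_\theta}}\;D(\theta)\,e^{-t}\,\nu(d\theta)\,dt,$$
in which each atom $(\theta,t)$ is independently decorated, in its second coordinate, by $\mathcal D_\theta$. Moreover $\max_{|u|=n}t_n(X_u)$ converges in law to a randomly shifted Gumbel variable.

The choice $\phi_n=\frac{d-4}2\log n$, $\nu=\mathfrak m$ is always allowed. It extends the extremal limit of [2] to every BRW satisfying (H1)–(H3). For BBM the intensity is $\pi^{-(d-1)/2}C_\theta D(\theta)e^{-t}d\theta\,dt$. (The arXiv version of [2] has $\pi^{-(d-1)/4}$. The difference comes from its Lemma 3.1, where the Laplace constant should be $(\sqrt2\pi)^{(d-1)/2}$.)

**Corollary.** Let $\mathbb G=\mathbb R^d$. Suppose $|v_\theta|$ attains its maximum $R$ exactly on a $q$-dimensional submanifold $M$, nondegenerately in the normal directions, and that $|\lambda_\theta|=\beta$ on $M$. Then
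$$\max_{|u|=n}|X_u|-Rn-\tfrac{q-3}{2\beta}\log n$$
converges in law to a randomly shifted Gumbel variable. Radially symmetric walks are the case $q=d-1$.

Let $Q=[0,1)^d$. A site $x\in\mathbb Z^d$ is *occupied* if $x+Q$ contains a particle of generation $n$, and *vacant* otherwise. Put $c_\theta=c_\theta(1_Q)$ and $\Delta=\operatorname{ess\,inf}_\theta c_\theta D(\theta)$.

**Theorem 4 (innermost hole and volume).** In probability,
$$\min_{x\text{ vacant}}y_n(x)+\log\log n\longrightarrow\log\frac{\Delta}{d-1},$$
$$\frac{\#\{x\text{ occupied}\}-\#\{x\in\mathbb Z^d:y_n(x)\le0\}}{n^{d-1}}\longrightarrow\int\big(\gamma+\log(c_\theta D(\theta))\big)\,\mathfrak m(d\theta),$$
where $\gamma$ is Euler's constant.

For BBM, the vacant site nearest to the origin is therefore at distance
$$\sqrt2n-\tfrac{d+2}{2\sqrt2}\log n-\tfrac1{\sqrt2}\log\log n+\tfrac1{\sqrt2}\log\tfrac\Delta{d-1}+o_P(1).$$

**Theorem 5.** Almost surely, $D\in L^1(S^{d-1})$ and $\operatorname{ess\,inf}D>0$. If the sums in (H1) have all moments, then almost surely $D\in L^p(S^{d-1})$ for every $p<\frac{d-1}{d-2}$ (every finite $p$ if $d=2$).

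So the threshold in [10] is sharp.

**Method.** We estimate the probability of hitting one unit cell, uniformly in the direction (Section 5), and then show that distant cells decouple (Section 7). Theorem 4 also needs a lower bound on the derivative martingale in all directions at once (Proposition 10). Conditioning on an early generation, truncating by barriers, and finding constants by a double limit follow [1, 7, 12].

## 2. Preliminaries

Throughout, $\epsilon=1/10$. Constants never depend on $\theta$, which we often omit from the notation.

**Many-to-one.** Under $\mathbf P$, let $(S_j)$ be the $\lambda_\theta$-tilted walk minus its mean $jv_\theta$, and put $V_j=-\lambda\cdot S_j$. Then
$$E\sum_{|u|=n}F\big((X_{u_j}-jv)_{j\le n}\big)=\mathbf E\big[e^{V_n}F((S_j)_{j\le n})\big].$$
Applying this at the first passage below $-s$ gives
$$P(\exists u:V(u)<-s)\le e^{-s}.\tag{1}$$
The local limit and Berry–Esseen theorems give
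$$\sup_z\mathbf P(|S_n-z|\le1)\le Cn^{-d/2},\qquad\sup_t\mathbf P(|V_n-t|\le1)\le Cn^{-1/2}.\tag{2}$$

**Geometry.** The map $\nabla\Lambda$ is a diffeomorphism onto an open convex set. The function $I(\nabla\Lambda(\lambda))=\lambda\cdot\nabla\Lambda(\lambda)-\Lambda(\lambda)$ is negative at $0$ and has positive derivative along open rays. So $\lambda_\theta$ is unique and smooth, $K=\nabla\Lambda\{s\lambda_\theta:0\le s\le1\}$, and $\theta\mapsto v_\theta$ is a diffeomorphism onto $\partial K$ inverting the Gauss map. In particular $\theta'\cdot(v_{\theta'}-v_\theta)\asymp|\theta-\theta'|^2$. Maximising over $\theta'$ gives
$$h_j(jv_\theta+s)\le\lambda_\theta\cdot s+C|s|^2/j.\tag{3}$$
The function $h_n(x)$ is Lipschitz and subadditive in $(n,x)$, and $\{h_n\le0\}=nK$.

Let $e_\theta$ be the normal to the hypersurface $\{\lambda_{\theta'}\}$ at $\lambda_\theta$, normalised by $\lambda_\theta\cdot e_\theta=1$. The first-order condition at $\theta=\theta_n(x)$ reads $x=nv_\theta+h_n(x)e_\theta$. By the tubular neighbourhood theorem, $(\theta_n,h_n)$ are smooth coordinates on $\{|h_n|\le cn\}$. There $\nabla h_n=\lambda_{\theta_n}$, $|\nabla\theta_n|\le C/n$, and Lebesgue measure equals
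$$(1+O(|h|/n))\,n^{d-1}\,\mathfrak m(d\theta)\,dh.\tag{4}$$
Hence, for slow $\phi_n$, uniformly over $|h_n(x)|\le\log^2n$ and $|p|\le n^{1/4}$,
$$\phi_n(\theta_n(x+p))=\phi_n(\theta_n(x))+o(1),\qquad t_n(x+p)=t_n(x)+\lambda_{\theta_n(x)}\cdot p+o(1).\tag{5}$$

**A global barrier.** Restricting the maximum in $h_j(x)$ to a $1/j$-net costs at most $C+C|x|/j$. So many-to-one and Jensen's inequality give
$$E\sum_{|u|=j}e^{h_j(X_u)}\le C(1+j)^{d-1}.\tag{6}$$
The event
$$\Omega_A=\{h_{|u|}(X_u)\le A+(d+1)\log(1+|u|)\text{ for all }u\}$$
therefore has probability at least $1-Ce^{-A}$. On it, $|X_u|\le C_A|u|$ and $V_\theta(u)\ge-C_A-|u|^\epsilon$ for all $u$ and $\theta$.

**Lemma 6.** Let $\phi_n$ be slow, and suppose $a_ne^{-\phi_n}\mathfrak m\to\nu$ weakly, for constants $a_n>0$. Let $\mu_n$ be the image of $a_nn^{1-d}e^{-\phi_n(\theta_n(x))}dx$ under $(\theta_n,t_n)$. Then $\mu_n\to\nu\otimes dt$ vaguely if $dx$ is Lebesgue measure. The same holds for counting measure on $\mathbb Z^d$ if $\nu$ does not charge rational directions.

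*Proof.* The first case is (4). In the second, the $\mu_n$ are locally bounded, by (5) and the first case. Let $\mu$ be a limit point, and put $T_p(\theta,t)=(\theta,t+\lambda_\theta\cdot p)$. By (5), $T_p\mu=\mu$ for $p\in\mathbb Z^d$, and $\int_QT_p\mu\,dp=\nu\otimes dt$. So $\mu$ does not charge rational directions. For other $\theta$ the group $\lambda_\theta\cdot\mathbb Z^d$ is dense, so the conditional measures of $\mu$ given $\theta$ are translation invariant. Thus $T_p\mu=\mu$ for all $p$, and $\mu=\nu\otimes dt$. ∎

## 3. Ballot estimates

Let $\mathsf g_t$ be the $N(0,t\Sigma)$ density, and put
$$\rho_t(p)=\frac{2}{\sigma^2t}(-\lambda\cdot p)_+\,\mathsf g_t(p),\qquad\kappa_\theta=\frac{2}{\sigma_\theta^2(2\pi)^{d/2}\sqrt{\det\Sigma_\theta}} .$$
Since $\mathsf g_{1/2}^2=\mathsf g_1(0)\mathsf g_{1/4}$, we have $\int\rho_{1/2}^2=\kappa$. The next lemma applies equally to the walk $-S$.

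**Lemma 7.** Let $a\ge0$, $\varsigma\in\{-1,0,1\}$ and $\tau=\min\{j\ge1:a+V_j<\varsigma j^\epsilon\}$.

(i) We have $\mathbf P(\tau>m)\le C(1+a)m^{-1/2}$ and $\mathbf E|a+V_\tau|\le C(1+a)^{2\epsilon}$. Hence $\mathbf E[a+V_m;\tau>m]=a+O((1+a)^{2\epsilon})$.

(ii) If $a\to\infty$ and $a/\sqrt m\to0$, then $\frac{\sqrt m}a\mathbf E[F(S_m/\sqrt m);\tau>m]-\int F\rho_1\to0$, uniformly over $F$ with $\|F\|_\infty+\operatorname{Lip}F$ bounded.

*Proof.* (i) We use positive correlation, in the spirit of [8]. We have
$$|a+V_\tau|\le2\tau^\epsilon+\sum_j(|V_j-V_{j-1}|-j^\epsilon)_+,$$
and the sum has bounded mean. Put $A_m=1+\max_{j\le m}\sqrt j\,\mathbf P(\tau>j)$. Integrating the tail gives $\mathbf E(\tau\wedge m)^\epsilon\le CA_m^{2\epsilon}$. The event $\{\tau>m\}$ is increasing in the increments of $V$. By Harris's inequality and optional stopping,
$$c\sqrt m\,\mathbf P(\tau>m)\le\mathbf E[(V_m)_+;\tau>m]\le\mathbf E[a+V_m+m^\epsilon;\tau>m]\le a+CA_m^{2\epsilon}.$$
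So $A_m\le C(1+a)$, and (i) follows.

(ii) By (i) at time $m/2$ and (2), the event $\{V_m\le2\delta\sqrt m\}$ contributes $O(\delta)+o(1)$. We may thus assume that $F$ has bounded derivatives of all orders and vanishes on $\{-\lambda\cdot p\le\delta\}$.

Let $\omega=-\Sigma\lambda/\sigma^2$. The reflection $\mathcal Rp=p+2(\lambda\cdot p)\omega$ preserves $\mathsf g_t$. Hence $\Phi(t,\cdot)=(F-F\circ\mathcal R)*\mathsf g_{1-t}$ vanishes on $\lambda^\perp$. It solves the backward heat equation and has bounded derivatives. By Taylor's formula, $\Phi(j/m,(a\omega+S_j)/\sqrt m)$ has drift $O(m^{-3/2})$ per step. Stopping at $\tau\wedge m$ gives
$$\mathbf E\Big[F\Big(\frac{a\omega+S_m}{\sqrt m}\Big);\tau>m\Big]=\Phi\Big(0,\frac{a\omega}{\sqrt m}\Big)+O\Big(\frac{1+\mathbf E|a+V_\tau|}{\sqrt m}\Big).$$
Finally, $\Phi(0,s\omega)=\int F(p)[\mathsf g_1(p-s\omega)-\mathsf g_1(p+s\omega)]dp=s\int F\rho_1+O(s^2)$. ∎

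Define
$$B_n^\varsigma(a,a')=\{a+V_j\ge\varsigma j^\epsilon\text{ and }a'+V_{n-j}-V_n\ge\varsigma j^\epsilon\text{ for }0\le j\le n/2\}.$$

**Lemma 8.** (i) For all $a,a'\ge0$ and all $z$,
$$\mathbf P(B_n^\varsigma(a,a'),\,|S_n-z|\le1)\le C(1+a)(1+a')n^{-(d+2)/2}.$$
Conditionally on any one increment being $p$, the bound for $\varsigma\ge0$ holds with an extra factor $C(1+|p|)^2$.

(ii) For each $\eta>0$ there is $A_0$ with the following property. For every cube $Q'$ and all large $n$, if $A_0\le a,a'\le n^{2/5}$, $|z|\le n^{2/5}$ and $z+nv\in\mathbb G$, then
$$\Big|\frac{\mathbf P(B_n^\varsigma(a,a'),\,S_n\in z+Q')}{\kappa\,|Q'|\,aa'\,n^{-(d+2)/2}}-1\Big|\le\eta .$$

*Proof.* (i) Apply Lemma 7(i) to the first and last $\lfloor n/8\rfloor$ increments, and (2) to the others. Deleting an increment $p$ leaves a walk that satisfies these constraints with $\varsigma=0$ and with $a,a'$ increased by $C|p|$.

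(ii) Let $m=\lfloor tn\rfloor$ with $t=(1-s)/2$ and $s$ small. First ignore the constraints between times $m$ and $n-m$. Apply the local limit theorem to the middle block, and Lemma 7(ii) to the first block and to the reversed last block. Let $n\to\infty$ and then $A_0\to\infty$. The probability, divided by $|Q'|aa'n^{-(d+2)/2}$, tends to
$$\iint\rho_t(p)\rho_t(p')\mathsf g_s(p'-p)\,dp\,dp',$$
which tends to $\kappa$ as $s\to0$.

An ignored constraint can fail only if $V_m<2\delta\sqrt n$, or if $V$ oscillates by $\delta\sqrt n/2$ in one half of the middle block. The first event contributes $O(\delta^2)$, by the same computation. For the second, use a maximal inequality in that half and the local limit theorem in the other half. It contributes $O(s^{-d/2}e^{-c\delta^2/s})$. Let $s\to0$ and then $\delta\to0$. After the limit in $n$, none of the errors depends on $Q'$. ∎

## 4. The derivative martingale in all directions

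Let $D_k^{[L]}(\theta)$ be the part of the sum $D_k(\theta)$ with $V_\theta(u)>L$. Put $\tilde D_k=D_k^{[k^{1/20}]}$.

**Lemma 9.** Uniformly in $\theta$,
$$E\big[\,|D_k-D|+|\tilde D_k-D|+k^{1/20}W_k\,;\,\Omega_A\big]\le C_Ak^{-2/5}.$$

*Proof.* Many-to-one and Lemma 7(i) give $E[W_k;\Omega_A]\le C_Ak^{-1/2}$. Also $|D_k-\tilde D_k|\le C_Ak^{1/20}W_k$ on $\Omega_A$.

Let $k\le k'\le2k$. Freeze each line of descent at its first generation in $[k,k']$ with $V<k^\epsilon$. Let $M$ be the sum of $Ve^{-V}$ over the frozen particles and the unfrozen particles of generation $k'$. Replacing an unfrozen $u$ by its children is a martingale increment of variance at most $C(1+V(u))^2e^{-2V(u)}$. Thus $E(M-D_k)^2\le Cke^{-k^\epsilon/2}$.

The difference $M-D_{k'}$ involves only frozen particles and their descendants. On $\Omega_A$ we may restrict to lines that respect the barrier $-C_A-j^\epsilon$. The frozen particles then have $|V|\le C_Ak^\epsilon$, and their weights $e^{-V}$ have expected sum at most $C_Ak^{-1/2}$. By Lemma 7(i) with $\varsigma=0$, the descendants of a frozen $w$ contribute at most $C_Ak^\epsilon e^{-V(w)}$ in absolute mean. Hence $E[|D_{k'}-D_k|;\Omega_A]\le C_Ak^{-2/5}$. Sum over dyadic scales. ∎

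In particular, $D$ is continuous in probability, and it is a.s. integrable against any fixed finite measure.

The lemma also gives an **averaging principle**. Suppose $\mu_n\to\mu$ weakly on $S^{d-1}\times[-T,T]$ and $k\to\infty$. Let $\Phi$ be continuous, and uniformly Lipschitz in its last variable. Then
$$\int\Phi(\theta,t,\tilde D_k(\theta))\,d\mu_n\longrightarrow\int\Phi(\theta,t,D(\theta))\,d\mu\quad\text{in probability.}\tag{7}$$
To see this, replace both $\tilde D_k$ and $D$ by the continuous function $D_j$, for a large fixed $j$.

**Proposition 10.** For every continuous $g>0$, almost surely
$$\liminf_k\,\inf_\theta g(\theta)\tilde D_k(\theta)\ \ge\ \operatorname{ess\,inf}gD\ >\ 0.$$

*Proof.* For $a\ge0$ put
$$Z_T^a=\sum_{|u|=T}(a+V(u))e^{-V(u)}1\{a+V(u_i)\ge i^\epsilon\text{ for all }i\le T\}.$$
We claim that
$$EZ_T^a=a+O((1+a)^{1/5}),\qquad E(Z_T^a)^2\le Ce^a.\tag{8}$$
The first statement is Lemma 7(i). For the second, consider the pairs whose last common ancestor is $w$, with $|w|=i$. By Lemma 7(i) and (H1), they contribute at most $C(1+a+V(w))^2e^{-2V(w)}$ in conditional mean. Since $a+V(w)\ge i^\epsilon$, the total is at most $Ce^a\sum_ie^{-i^\epsilon/2}$.

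Let $L_k=(\log k)^{2/3}$ and $\eta_k=C(\log k)^{-1/6}$, and let $\Theta_k$ be a $k^{-3}$-net of polynomial size. On $\Omega_A$, for large $k$,
$$D_j^{[L-1]}(\theta)\ge(1-1/k)D_j^{[L]}(\theta')\qquad(j\le k,\ L\ge2,\ |\theta-\theta'|\le k^{-3}).\tag{9}$$

*Step 1: mass is not lost.* We show that almost surely, for large $k$, all $\theta\in\Theta_k$ and all $j\le k/2$,
$$D_k^{[k^{1/15}]}(\theta)\ge(1-\eta_k)D_j^{[L_k]}(\theta)-\eta_k.\tag{10}$$
For $|w|=j$ with $V(w)>L_k$, let $Z_w$ be $e^{-V(w)}$ times the copy of $Z^a_{k-j}$ rooted at $w$, with $a=V(w)-\sqrt{\log k}$. The left side of (10) dominates $\sum Z_w$. Given $\mathcal F_j$, the $Z_w$ are independent and nonnegative. By (8), their means are at least $(1-\eta_k/2)V(w)e^{-V(w)}$, and their second moments are at most $Ce^{-\sqrt{\log k}}e^{-V(w)}$.

Take $s=\log^3k$. The inequality $e^{-x}\le1-x+x^2/2$ gives
$$E[e^{-s\sum Z_w}\mid\mathcal F_j]\le\exp\big(-s(1-\eta_k)D_j^{[L_k]}\big).$$
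So (10) fails with probability at most $e^{-s\eta_k}$. Apply a union bound and Borel–Cantelli.

*Step 2: fast particles create mass.* We show that almost surely, for large $k$ and all $\theta\in\Theta_k$, some $j\in[k/4,k/2]$ satisfies
$$\min_{|w|=j}V_\theta(w)>L_k\quad\text{or}\quad D_j^{[L_k]}(\theta)\ge\log k.\tag{11}$$
By compactness there are $p_0,c_0,C_0>0$ such that, in every direction, a particle has a child with $V$-increment in $[-C_0,-c_0]$ with probability at least $p_0$. By (8) and Paley–Zygmund, $P(Z_T^{a_0}\ge1)\ge c$ for a fixed large $a_0$ and all $T$.

Let $T=\lfloor\sqrt k\rfloor$, and suppose some $w$ in generation $j$ has $V(w)\in[-\log^2k,L_k]$. With conditional probability at least $e^{-CL_k}=k^{-o(1)}$, the following two things happen. After $O(L_k)$ generations, $w$ has a descendant $w'$ with $V(w')\in[-2\log^2k,-L_k]$. Then the copy of $Z^{a_0}$ rooted at $w'$ and run until generation $j+T$ is at least $1$.

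The particles counted in this copy satisfy $V(u)\ge\frac12(a_0+V(u)-V(w'))>L_k$. Hence $D_{j+T}^{[L_k]}\ge e^{L_k}/2\ge\log k$.

There are of order $\sqrt k$ successive trials in $[k/4,k/2]$, and on $\Omega_A$ all these generations have $V\ge-\log^2k$. So the probability that $\Omega_A$ holds and no $j$ satisfies (11) is at most $\exp(-k^{1/3})$. Apply Borel–Cantelli again.

*Step 3: without fast particles, $D_j$ predicts $D$.* Fix $0<t<t'$, and consider the open set
$$O_j=\{\theta:\min_{|w|=j}V_\theta(w)>L,\ g(\theta)D_j(\theta)<t\}.$$
Condition on $\mathcal F_j$ and take $\theta\in O_j$. By (1), some later particle has $V<0$ with probability at most $W_j\le C/L$. By Lemma 7(i), the part of $D_n$ from lines that stay nonnegative after time $j$ has mean at most $(1+CL^{-4/5})D_j$. For a large fixed $L$, Fatou's lemma and Markov's inequality give $P(g(\theta)D(\theta)<t'\mid\mathcal F_j)\ge c>0$.

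Integrating over $O_j$ shows that $P(\operatorname{ess\,inf}gD\le t'\mid\mathcal F_j)\ge c$ whenever $O_j\neq\emptyset$. By Lévy's zero–one law, $O_j$ is eventually empty on $\{\operatorname{ess\,inf}gD>t'\}$. On that event, either alternative in (11) gives $gD_j^{[L_k]}\ge t$ for large $k$. Now (9) and (10), with $t,t'$ ranging over the rationals, prove the first inequality.

*Step 4: positivity.* Let $k_i=2^{2^i}$. By (9) and (10), eventually
$$\tilde D_{k_{i+1}}\ge(1-2\eta_{k_i})\tilde D_{k_i}-2\eta_{k_i}$$
on the whole sphere, and these errors are summable. By Lemma 9, $\tilde D_{k_i}(\theta)\to D(\theta)$ a.s. for each $\theta$. So for large $i$ we have $D\ge(1-\delta_i)\tilde D_{k_i}-\delta_i$ almost everywhere, where $\delta_i\to0$.

Fix $\theta_0$. We have $D(\theta_0)>0$, and $\tilde D_{k_i}$ is lower semicontinuous. Hence some deterministic neighbourhood $O$ of $\theta_0$ satisfies $P(\operatorname{ess\,inf}_OD>0)>0$. Now $D=\sum_{|w|=j}e^{-V(w)}D^{(w)}$ almost everywhere, where the $D^{(w)}$ are independent copies of $D$. Their number tends to infinity, so this probability equals $1$. Compactness finishes the proof. ∎

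**Proof of Theorem 5.** Only the $L^p$ claim remains. Fix $\alpha>(d-2)/2$.

On $\Omega_A$, a particle with $n\le|u|\le2n$ and $h_{|u|}(X_u)>\alpha\log n$ has $V_\theta(u)\le C-\alpha\log n$ for some $\theta$ in an $n^{-1/2}$-net. For given $\theta$, apply many-to-one at the first such generation, together with Lemma 7(i). The probability is at most $C_An^{-\alpha-1/2}$. The union bound $C_An^{(d-2)/2-\alpha}$ is summable over powers of $2$. So the events $\Omega'_A$, defined like $\Omega_A$ with $\alpha$ in place of $d+1$, have probability tending to $1$.

On $\Omega'_A$, for large $s$, level $-s$ cannot be reached before generation $c_Ae^{s/\alpha}$. The same estimate then gives
$$P(\inf_uV_\theta(u)<-s,\ \Omega_A')\le C_Ae^{-s(1+1/(2\alpha))}.\tag{12}$$

Let $Y_T^a$ be the sum of $(a+V(u))e^{-a-V(u)}$ over those $|u|=T$ whose line keeps $a+V\ge0$. We claim that $E(Y_T^a)^q\le C_q(1+a)e^{-a}$ for all integers $q\ge1$. For $q=1$ this is Lemma 7(i).

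For larger $q$, constant $q$-tuples contribute at most $EY_T^a$. Any other tuple is divided among at least two children of its last common ancestor $w$. By induction and the moment assumption, the tuples with a given $w$ contribute at most $Ce^{-3(a+V(w))/2}$. With $\tau$ as in Lemma 7 for $\varsigma=0$, their total is at most
$$Ce^{-a}\sum_i\mathbf E[e^{-(a+V_i)/2};\tau>i]\le C(1+a)e^{-a}\sum_i(1+i)^{-3/2}.$$
The last inequality is the proof of Lemma 8(i) applied to $V$ alone. This proves the claim.

On $\{\inf V\ge-s\}$ we have $D\le e^s\liminf_TY_T^s$. Hence $P(D>e^{(1+\delta)s},\inf V\ge-s)\le C_qe^{-\delta qs}$ for every $q$. With (12), this gives $\sup_\theta E[D(\theta)^p;\Omega'_A]<\infty$ for $p<1+1/(2\alpha)$. Apply Fubini's theorem and let $\alpha\downarrow(d-2)/2$. ∎

## 5. The probability of hitting a cell

Fix $f\in\mathcal T$, a direction $\theta$, and a target $x=nv+z\in\mathbb G$. Put
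$$b=-\lambda\cdot z,\qquad y=\tfrac{d+2}2\log n-b,\qquad\text{so that}\qquad e^bn^{-(d+2)/2}=e^{-y}.$$
Mark each particle $u$ of generation $n$ independently with probability $f(X_u-x)$. Let $U_n^f(x)$ be the probability that some particle is marked. By Fubini and dominated convergence, $U^f_n\in\mathcal T$. The *far regime* is $n\to\infty$ with $|z|\le n^{1/3}$ and $y\ge\log^3n$.

Fix $\ell$. For $|w|=n-\ell$, put $p(w)=x-X_w$. Let $a(p)=\lambda\cdot(p-\ell v)$, so that $a(p(w))=V(w)-b$. Define
$$\mathcal A=\{p:|p-\ell v|\le\ell,\ a(p)\ge\ell^{2\epsilon}\},\qquad J_{\theta,\ell}(\psi)=\kappa_\theta\int_{\mathbb G}a(p)_+e^{a(p)}\psi(p)\,dp .$$

Call $w$ *successful* if it has a marked descendant. Call it *good* if $p(w)\in\mathcal A$ and its path lies in $B^{1}_{n-\ell}(y-\sqrt y,\ a(p(w))-\ell^\epsilon)$. Let $R(w)$ be the sum of $e^{\lambda\cdot(X_u-x)}=e^{b-V(u)}$ over the particles $u$ of generation $n$ that do not descend from $w$.

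**Proposition 11.** (i) For all $n\ge1$, $\theta$ and $x$, we have $U_n^f(x)\le C(1+y_+)e^{-y}$.

There are $\eta_\ell\to0$ such that, for each large $\ell$, the following hold uniformly in $\theta$ and in the far regime.

(ii) For $\psi\in\mathcal T$ with $\psi\le U_\ell^f$,
$$E\sum_{w\text{ good}}\psi(p(w))=(J_{\theta,\ell}(\psi)+O(\eta_\ell)+o(1))\,ye^{-y}.$$

(iii) We have
$$P(\text{some successful }w\text{ is not good})+E\sum_{w\text{ good and successful}}R(w)\le(\eta_\ell+o(1))\,ye^{-y}.$$

(iv) $U_n^f(x)=(c_\theta(f)+o(1))ye^{-y}$, where $c_\theta(f)=\lim_\ell J_{\theta,\ell}(U_\ell^f)$. This limit is continuous in $\theta$, and it is positive if $\int f>0$.

*Proof.* We may assume that $y\ge0$. We may also assume that $n$ is large, because $f(p)\le Ce^{\lambda\cdot p}$ implies $U_n^f(x)\le Ce^b$. The sequence $\eta_\ell$ may change from line to line.

Call $w$ *admissible* if $V(w_j)\ge-y$ for all $j$, and $V(w_{n-i})\ge b-i^\epsilon$ for $\ell\le i\le n$.

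*Step 1: inadmissible particles.* By (1), we may discard the event that some particle has $V<-y$, at cost $e^{-y}$. An inadmissible successful particle then has a first ancestor $w'$, in some generation $n-i$, with $V(w')<b-i^\epsilon$. Necessarily $\ell\le i\le(\frac{d+2}2\log n)^{10}$. By subadditivity of $j^\epsilon$, the path of $w'$ lies in $B^{-1}_{n-i}(y,0)$.

The first moment gives $U_i^f(p)\le\min(1,Ce^{Ci-|p|})$. The sum of this bound over unit cells is $O((1+i)^d)$. By many-to-one and Lemma 8(i), the probability that an inadmissible successful particle exists is at most
$$e^{-y}+C(1+y)e^{-y}\sum_{i\ge\ell}(1+i)^de^{-i^\epsilon}.$$

*Step 2: localisation.* Many-to-one gives
$$e^{a(p)}U_\ell^f(p)\le G(p):=C\,\mathbf Ee^{-|S_\ell+\ell v-p|}.$$
The function $G$ varies by a bounded factor over unit distances. An admissible path lies in $B^{-1}_{n-\ell}(y,a(p(w))+\ell^\epsilon)$. By Lemma 8(i), the expected number of admissible successful $w$ with $p(w)$ in a given unit cell is at most
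$$C(1+y)e^{-y}\int_{\text{cell}}(1+\ell^\epsilon+|a(p)|)G(p)\,dp.$$
With $\ell=0$, this and Step 1 prove (i).

By (2) and exponential moments, the integral over the cells that meet $\mathcal A^c$ is $O(\ell^{4\epsilon-1/2})=O(\ell^{-1/10})$. So these cells are negligible. Likewise $J(\psi)=J'(\psi)+O(\eta_\ell)$, where $J'$ is the integral restricted to $\mathcal A$.

*Step 3: first moments.* From now on we work in the far regime, where good particles are admissible. On $\mathcal A$ we have $a\pm\ell^\epsilon=a(1+O(\ell^{-\epsilon}))$. Cut $\mathcal A$ into small cubes and use Lemma 8(ii), with upper and lower Riemann sums. This gives
$$E\sum\psi(p(w))=\big((1+O(\eta_\ell))J'(\psi)+o(1)\big)ye^{-y},\tag{13}$$
both for the sum over good $w$ and for the sum over admissible $w$ with $p(w)\in\mathcal A$.

*Step 4: other branches.* Let $Y(u)$ be the sum of $e^{V(u)-V(s)}$ over the children $s$ of $u$. Given the line of $w$ and the children of its strict ancestors, $R(w)$ is independent of the subtree of $w$. Its conditional mean is at most
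$$\sum_{j<n-\ell}e^{b-V(w_j)}Y(w_j).$$
For good $w$, the factor $e^{b-V(w_j)}$ is at most $n^{(d+2)/2}e^{-\sqrt y-j^\epsilon}$ in the first half of the path. In the second half it is at most $e^{-\ell^\epsilon-(n-\ell-j)^\epsilon}$. These bounds sum to $O(e^{-\ell^\epsilon})+o(1)$.

In the many-to-one formula, the factor $Y(w_j)$ replaces the law of one increment by a finite measure. By (H1), its mass and second moment are bounded. The conditional form of Lemma 8(i) therefore gives, for each $j$,
$$E\sum_{w\text{ good}}U_\ell^f(p(w))Y(w_j)\le C\ell\,ye^{-y}.$$
This proves the bound on $R$ in (iii).

*Step 5: conclusion.* Let $M$ be the number of good successful particles. At most one of them can be an ancestor of all the marked particles. Since $f(p)\le Ce^{\lambda\cdot p}$, Step 4 gives
$$U_n^f(x)\ge EM-(\eta_\ell+o(1))ye^{-y}.$$
With (i) and (13), this shows that $J'(U_\ell^f)\le C$ for large $\ell$. Now (ii) follows from (13). The rest of (iii) follows from Steps 1 and 2, after subtracting the two versions of (13).

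Consequently
$$|U_n^f(x)/(ye^{-y})-J_{\theta,\ell}(U_\ell^f)|\le\eta_\ell+o(1).$$
The first term does not depend on $\ell$. So the continuous functions $\theta\mapsto J_{\theta,\ell}(U_\ell^f)$ are uniformly Cauchy, which proves (iv) apart from positivity.

If $\int f>0$, choose a cube $Q'$ on which $f\ge c>0$. Let $M'$ count the particles of generation $n$ in $x+Q'$ whose path lies in $B_n^1(y-\sqrt y,A_0)$, for a large fixed $A_0$. Lemma 8 gives $EM'\asymp ye^{-y}$. The computation of Step 4, now in generation $n$, gives $EM'^2\le Cye^{-y}$. Cauchy–Schwarz yields $U_n^f(x)\ge cye^{-y}$. ∎

## 6. Proofs of Theorems 1 and 2

From now on $k=\lfloor n^{1/4}\rfloor$, and $P_k,E_k$ denote conditioning on $\mathcal F_k$.

Let $x=nv_\theta+z$ with $|z|\le\log^3n$. For the subtree of a particle $w$ of generation $k$, the parameter $y$ becomes $y+V(w)+o(1)$. On $\Omega_A$, this subtree is in the far regime if $V(w)>k^{1/20}$. Apply Proposition 11(iv) to these particles and 11(i) to the others. On $\Omega_A$ we obtain, uniformly,
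$$H(x):=\sum_{|w|=k}U^f_{n-k}(x-X_w)=e^{-y}\big[(c_\theta(f)+o(1))\tilde D_k(\theta)+\varrho\big],\qquad0\le\varrho\le Ck^{1/20}W_k(\theta).\tag{14}$$
Also
$$P_k(\text{no mark})=\prod_{|w|=k}(1-U^f_{n-k}(x-X_w))\le e^{-H(x)}.$$
For bounded $y$, the largest summand of $H(x)$ tends to $0$ in probability, by Lemma 9. That lemma then gives, uniformly,
$$P_k(\text{no mark})-\exp(-c_\theta(f)D(\theta)e^{-y})\longrightarrow0\quad\text{in }L^1.\tag{15}$$
The proofs of Proposition 11 and of (15) also apply when $d=1$.

**Lemma 12.** Suppose $\int f>0$. There are events $\mathcal E_n$ with $P(\mathcal E_n)\to1$ such that $P(\mathcal E_n,\text{ no mark})\le n^{-d-1}$ whenever $n$ is large and $h_n(x)\le-\log^2n$.

*Proof.* We first show that $U_n^f(x)\ge cn^{-d-3}$ for $x\in nK\cap\mathbb G$ and large $n$. Put $\lambda=\nabla I(x/n)$, $I_0=I(x/n)\le0$ and $S_u=X_u-|u|x/n$. Choose a cube $Q'$ on which $f\ge c$. Let $M$ count the particles of generation $n$ in $x+Q'$ with $\lambda\cdot S_{u_j}\le C$ for all $j$.

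Every path that ends in $x+Q'$ has a cyclic rearrangement of its increments that satisfies this constraint. So the local limit theorem gives $EM\ge cn^{-1-d/2}e^{-nI_0}$. Splitting pairs at their last common ancestor gives
$$EM^2\le C\sum_{j\le n}e^{-2(n-j)I_0}E\sum_{|w|=j}e^{2\lambda\cdot S_w}1\{\lambda\cdot S_w\le C\}\le Cne^{-2nI_0}.$$
The claimed bound follows by Cauchy–Schwarz.

Now let $j=\lceil\log^{3/2}n\rceil$. Let $\mathcal E_n$ be the event that generation $j$ has at least $e^{cj}$ particles, all within distance $Cj$ of $0$. For suitable constants, $P(\mathcal E_n)\to1$. On this event, $x-X_w\in(n-j)K$ for all $|w|=j$. So the conditional probability of no mark is at most $\exp(-ce^{cj}n^{-d-3})$. ∎

**Proof of Theorem 1.** Use (15) when $|y_n(x)|\le T$. Since $D$ is positive and continuous in probability, the family $\log D(\theta)$ is tight. For large $T$ and $y_n(x)>T$, both terms are close to $1$ in $L^1$, by Proposition 11(i). For $y_n(x)<-T$, both are close to $0$, by (14) and Lemma 12. ∎

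**Proof of Theorem 2.** Write $\Lambda_\theta=\Lambda(\lambda_\theta)=\lambda_\theta\cdot v_\theta>0$. By monotonicity in $n$, it suffices to treat bounded $y=\Lambda_\theta(T-n)+\frac{d+2}2\log n$. Then $n/T\to1$.

Let $f_i(p)$ be the probability that a BRW started at $p$ visits $B$ within $i$ steps. Then $f_i\in\mathcal T$, and a visit to $x+B$ during $[n-i,n]$ has probability $U_{n-i}^{f_i}(x)$. By (15), this equals
$$1-E\exp(-\hat c_{\theta,i}D(\theta)e^{-y})+o(1),\qquad\hat c_{\theta,i}=c_\theta(f_i)e^{-i\Lambda_\theta}.$$
For every $x$ we have $0\le U^{f_{i+1}}_{n-i-1}-U^{f_i}_{n-i}\le U^{1_B}_{n-i-1}$. So Proposition 11(iv) gives $0\le\hat c_{\theta,i+1}-\hat c_{\theta,i}\le Ce^{-ci}$. Thus $\hat c_{\theta,i}$ converges uniformly to a positive continuous function $\hat c_\theta$.

Finally, for large $n$, the parameter $y$ at a time $1\le j\le n$ is at least $y+\Lambda_\theta(n-j)/2$. By Proposition 11(i), a visit before time $n-i$ has probability $O(e^{-ci})$. Let $i\to\infty$. ∎

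## 7. Distant cells decouple

Fix $0<\zeta\le1/(10d)$ and put $r=\lfloor n^\zeta\rfloor$. Call a particle $u$ of generation $n$ *regular* if
$$h_j(X_{u_j})\le-\log^3n\qquad\text{for all }k\le j\le n-r .$$
This definition involves no direction. Let $\Pi$ count the pairs of regular particles in $\{h_n\ge-2\log^2n\}$ that have the same ancestor in generation $k$ and are more than $r^2$ apart.

**Lemma 13.** (i) For large $n$ and $|h_n(x)|\le\log^2n$, the cell $x+Q$ contains an irregular particle with probability at most $r^{-1/3}e^{-y_n(x)}$.

(ii) Given $\mathcal F_k$, each particle of generation $k$ has a regular descendant in $\{h_n\ge-2\log^2n\}$ with probability $o(1)$, uniformly.

(iii) $E\Pi=O(n^{-q})$ for every $q$.

*Proof.* (i) Take $\theta=\theta_n(x)$ and $L=2\log^3n$. By (1), we may ignore lines that go below $V=-L$. Apply many-to-one, which produces a factor at most $Cn^{(d+2)/2}e^{-y_n(x)}$.

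Outside an event of $\mathbf P$-probability $Cne^{-c\log^2n}$, we have $|S_j|\le\sqrt j\log n$ for $k\le j\le n$. By (3), irregularity then forces $V_j\le L$ for some $j\in[r,n-r]$. Also $V\ge-L$ throughout, and $|V_n|\le L$.

Suppose there is such a $j\le n/2$. Use Lemma 7(i) up to time $r$, the Markov property at the first such $j$, and Lemma 8(i) afterwards. The probability is at most $CL^3r^{-1/2}n^{-(d+2)/2}$. For $j>n/2$, reverse time.

(ii) By subadditivity and (6), a particle $w$ of generation $j$ has on average at most $Cn^{d-1}e^{2\log^2n+h_j(X_w)}$ descendants in $\{h_n\ge-2\log^2n\}$. If it has a regular descendant and $j=k$, then $h_j(X_w)\le-\log^3n$.

(iii) By the same bound, (H1) and (6), pairs with last common ancestor in $[k,n-r)$ contribute at most $n^Ce^{4\log^2n-\log^3n}$.

For the other pairs $(u,u')$, bound the indicator by $e^{2\log^2n+h_n(X_u)}e^{|X_u-X_{u'}|-r^2}$ and condition on generation $n-r$. Minkowski's inequality and (H1) give $E(\sum_{|u|=r}e^{t|X_u|})^2\le e^{C_tr}$. So these pairs contribute at most $n^Ce^{2\log^2n+Cr-r^2}$. ∎

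Let $\iota(x)$ be the $P_k$-probability that $x+Q$ contains an irregular particle. Let $\iota_w(x)$ be the same probability for descendants of a given $w$ in generation $k$. By independence,
$$\sum_w\iota_w(x)\le2\iota(x)\qquad\text{whenever }\iota(x)\le\tfrac12.\tag{16}$$

## 8. The outermost particles

**Proof of Theorem 3.** Let $g:S^{d-1}\times\mathbb R\to[0,1]$ be continuous with compact support. Now mark each $u$ of generation $n$ with probability $g(\theta_n(X_u),t_n(X_u))$. We compute the limit of $P_k(\text{no mark})$.

Choose $T$ so that $x+Q$ can contain a mark only if $x\in\mathcal X=\{x\in\mathbb G:|t_n(x)|\le T\}$. By Lemma 6, the image of $e^{-y_n(x)}1_{\mathcal X}\,dx$ under $(\theta_n,t_n)$ converges weakly to $e^{-t}1_{|t|\le T}\,\nu(d\theta)dt$. By Lemma 13(i), the set $\mathcal X+Q$ contains an irregular particle with probability $O(r^{-1/3})$. In particular $\sup_{\mathcal X}\iota\to0$ in probability.

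For a particle $\xi$ of generation $k$, let $N(\xi)$ count its regular marked descendants, and let $N_x(\xi)$ count those in $x+Q$. With the convention $0/0=0$, we have $1\{N(\xi)\ge1\}=\int N_x(\xi)/N(\xi)\,dx$. By Lemma 13(ii),
$$P_k(\text{no mark})=e^{-\Xi_n}+o_P(1),\qquad\Xi_n=\int_{\mathcal X}\sum_\xi E_k\frac{N_x(\xi)}{N(\xi)}\,dx.$$

*Step 1: reduction to the last $\ell$ generations.* Fix $x\in\mathcal X$ and put $\theta=\theta_n(x)$. By Proposition 11(i) and Lemma 9, the particles $\xi$ with $V_\theta(\xi)\le k^{1/20}$ contribute $o_P(1)$ to $\Xi_n$.

For every other $\xi$, work on $\Omega_A$ and apply Section 5 to its subtree, with target $x$ and $f=1_Q$. Thus "successful" means having a descendant in $x+Q$. For $|w|=n-\ell$, let $N'(w)$ and $N'_x(w)$ count all its marked descendants and those in $x+Q$. We have
$$\frac{N_x(\xi)}{N(\xi)}=\sum_{w\text{ good descendant of }\xi}\frac{N'_x(w)}{N'(w)}\tag{17}$$
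unless the subtree contains one of the following:

1. a successful $w$ that is not good;
2. a good successful $w$, and a particle $u$ of generation $n$ not descending from $w$, with $\lambda\cdot(X_u-x)\ge-C$;
3. an irregular particle in $x+Q$;
4. a pair counted by $\Pi$.

Indeed, suppose none of these occurs, and let $u$ be a marked particle in $x+Q$. It is regular, so all descendants of its ancestor $w$ are regular, and $w$ is good. Every other regular marked descendant of $\xi$ lies within distance $r^2$ of $u$. By (5) and the absence of item 2, it descends from $w$.

The error in (17) is at most the sum of the indicators of items 1, 3 and 4, plus the number of $w$ in item 2. Take $E_k$, sum over $\xi$ and integrate over $x$. Items 3 and 4 give $o_P(1)$, by Lemma 13 and (16). By Proposition 11(iii), items 1 and 2 give at most
$$C(\eta_\ell+o(1))\int_{\mathcal X}e^{-y_n(x)}\tilde D_k(\theta_n(x))\,dx,$$
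and this integral is tight by (7).

*Step 2: the main term.* Run a BRW for $\ell$ steps, and mark $u$ with probability $g(\theta,t+\lambda_\theta\cdot(X_u-p))$. Let $\psi_{\theta,t}(p)$ be the expected fraction of the marked particles that lie in $p+Q$. Then $\psi_{\theta,t}\in\mathcal T$ and $\psi_{\theta,t}\le U_\ell^{1_Q}$. Moreover $\psi_{\theta,t}$ is continuous in $(\theta,t)$, uniformly for bounded $p$.

By (5), the conditional mean of $N_x'(w)/N'(w)$ for good $w$ is $\psi_{\theta,t_n(x)}(p(w))+o(1)$. The expected number of good particles in Proposition 11 is $O_\ell(ye^{-y})$, by Lemma 8(i). So Proposition 11(ii) applies uniformly to this compact family. Together with (7), it gives
$$\Xi_n=\int D(\theta)\Big[\int e^{-t}J_{\theta,\ell}(\psi_{\theta,t})\,dt\Big]\nu(d\theta)+\text{error},\tag{18}$$
where the error tends to $0$ in probability as $n\to\infty$ and then $\ell\to\infty$. The bracket is bounded uniformly in $\theta$ and $\ell$.

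*Step 3: identification.* In the bracket, substitute $a=a(p)-t$ for $t$. The marking probability becomes $g(\theta,-a-V_\theta(u))$, which does not depend on $p$. Let $\pi_\ell(a)$ be the probability of at least one mark. The fraction of marks in $p+Q$ integrates over $p$ to the indicator that there is a mark. Also $a(p)=a+O(1)$ on the support of the integrand. So the bracket equals
$$\kappa_\theta\int_{-C}^\infty(a_++O(1))\,e^a\pi_\ell(a)\,da.$$
Many-to-one and (2) give $e^a\pi_\ell(a)\le C\ell^{-1/2}$. Splitting the integral at $a=\ell^{1/4}$ shows that the bracket is $\kappa_\theta\int_0^\infty ae^a\pi_\ell(a)\,da+o(1)$ as $\ell\to\infty$.

For $\nu$-a.e. $\theta$, the one-dimensional BRW $-V_\theta$ satisfies (H1)–(H3) on $\mathbb R$, with $\lambda=1$ and $v=0$. Apply Proposition 11(iv) and (15) to it, with $f=g(\theta,\cdot)$ and $x=-\frac32\log n$. Compare the result with Madaule's theorem. Since $s\mapsto Ee^{-sD(\theta)}$ is injective,
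$$\frac{2}{\sigma_\theta^3\sqrt{2\pi}}\lim_\ell\int_0^\infty ae^a\pi_\ell(a)\,da=C_\theta\int e^{-t}\Big(1-E\prod_{s\in\mathcal D_\theta}(1-g(\theta,t+s))\Big)dt.$$
Insert this into (18) and use dominated convergence. Then $P_k(\text{no mark})$ converges in probability to the conditional generating functional of the stated decorated Cox process. This proves the convergence in law.

For the maximum, apply (14) with $f=1_Q$ and sum over the cells with $t_n\ge T$ and $h_n\le\log^2n$. By Lemma 9, $\limsup_nP(\max t_n(X_u)>T)\to0$ as $T\to\infty$. Hence the maximum converges to the top atom of the limit. ∎

**Proof of the Corollary.** Take
$$\phi_n=\min\{\beta n(R-|v_\theta|)+\tfrac{q-3}2\log n,\ (d+2)\log n\}.$$
This sequence is slow, and Laplace's method gives a nonzero limit $\nu$ carried by $M$.

On $M$ we have $v_\theta=R\theta$. Hence $\beta|x|=\beta n|v_{\theta_n(x)}|+h_n(x)+o(1)$ whenever $|h_n(x)|\le\log^2n$ and $\theta_n(x)$ is within $n^{-1/4}$ of $M$. Where the truncation is inactive, this says that
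$$\beta(|x|-Rn)-\tfrac{q-3}2\log n=t_n(x)+o(1).$$
On $\Omega_A$, both sides tend to $-\infty$ uniformly over all other particles. Apply Theorem 3. ∎

## 9. Holes and volume

**Proof of Theorem 4.** Take $f=1_Q$.

*No deep holes.* By Lemma 12, with probability tending to $1$ no site with $h_n\le-\log^2n$ is vacant. Fix $t>0$. By (14) and Proposition 10, almost surely on $\{\Delta>t\}$, for large $n$,
$$P_k(x\text{ vacant})\le\exp(-te^{-y_n(x)})\qquad\text{for all }x\text{ with }|h_n(x)|\le\log^2n.\tag{19}$$
There are $O(n^{d-1}\log^2n)$ such sites. So if $st>d-1$, the probability that $\Delta>t$ and some vacant site has $e^{-y_n(x)}\ge s\log n$ tends to $0$.

*A variance bound.* Let $F_x$ be the event that $x+Q$ contains no regular particle. Let $p_w(x)$ be the $P_k$-probability that $w$, in generation $k$, has a regular descendant there. Consider sites with $|h_n|\le\log^2n$. By Lemma 13(ii),
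$$P_k(F_x)=\prod_w(1-p_w(x))\ge e^{-(1+o(1))H(x)}.$$
Let $p_w(x,x')$ be the probability that $w$ has regular descendants in both cells. If $|x-x'|>2r^2$, then $\sum_wp_w(x,x')\le E_k\Pi$. Therefore
$$P_k(F_x\cap F_{x'})=\prod_w\big(1-p_w(x)-p_w(x')+p_w(x,x')\big)\le e^{4E_k\Pi}P_k(F_x)P_k(F_{x'}).$$
So for any $\mathcal F_k$-measurable set $\mathcal X$ of such sites, $N=\sum_{x\in\mathcal X}1_{F_x}$ satisfies
$$\operatorname{Var}(N\mid\mathcal F_k)\le o_P(1)(E_kN)^2+Cr^{2d}E_kN.\tag{20}$$

*Existence of holes.* Fix $t>0$ and $0<s<s'$ with $s't<d-1$. Choose $\zeta$ so small that $2d\zeta<d-1-s't$. Let $\mathcal X$ be the set of sites with
$$s\log n\le e^{-y_n(x)}\le s'\log n,\qquad H(x)\le te^{-y_n(x)},\qquad\iota(x)\le r^{-1/4}.$$
Lemma 6, with constant $\phi_n$, applies to the shell defined by the first condition. On $\{\Delta<t\}$, the set $\{c_\theta D(\theta)<t\}$ has positive measure. By (7), (14) and Lemma 9, a positive limiting fraction of the shell then satisfies the second condition. By Lemma 13(i), only a fraction $o_P(1)$ fails the third.

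Thus on $\{\Delta<t\}$, outside an event of vanishing probability,
$$E_kN\ge n^{d-1-s't-o(1)}\gg r^{2d},$$
and by (20), $N\ge E_kN/2$.

It remains to account for irregular particles. For $x\in\mathcal X$, independence and (16) give
$$P_k(F_x,\ x\text{ occupied})\le\sum_w\iota_w(x)\prod_{w'\ne w}(1-p_{w'}(x))\le4r^{-1/4}P_k(F_x).$$
By Markov's inequality, only $o_P(E_kN)$ of the sites counted by $N$ are occupied. So on $\{\Delta<t\}$, outside an event of vanishing probability, some vacant site has $e^{-y_n(x)}\ge s\log n$.

The two bounds show that $\max_{x\text{ vacant}}e^{-y_n(x)}/\log n\to(d-1)/\Delta$ in probability. This is the first assertion.

*Volume.* Take $\mathcal X=\{x\in\mathbb Z^d:|y_n(x)|\le T\}$. By Lemma 13(i) and (20), the number of vacant sites in $\mathcal X$ is
$$\sum_{x\in\mathcal X}P_k(x\text{ vacant})+o_P(n^{d-1}).$$
By Theorem 1, Lemmas 6 and 9, and (7), this number divided by $n^{d-1}$ converges in probability to
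$$\int\!\!\int_{-T}^T\exp(-c_\theta D(\theta)e^{-y})\,dy\,\mathfrak m(d\theta).$$
By Proposition 11(i), the expected number of occupied sites with $y_n>T$ is $O(n^{d-1}Te^{-T})$ on $\Omega_A$. By (19) and Lemma 12, the number of vacant sites with $y_n<-T$, divided by $n^{d-1}$, tends to $0$ in probability as $n\to\infty$ and then $T\to\infty$.

Subtract the number of sites with $-T\le y_n\le0$, which is given by Lemma 6, and let $T\to\infty$. The second assertion follows from
$$\int_{\mathbb R}\big(1-e^{-ae^{-y}}-1_{y\le0}\big)\,dy=\gamma+\log a$$
and from the integrability of $\log(c_\theta D(\theta))$, which holds by Theorem 5. ∎
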